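\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cha}{char}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
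\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\et}{\text{\'et}}
\title{The Theorem of the Base for Rigid Analytic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a proper rigid analytic space over a complete algebraically closed non-archimedean field. We show that the N\'eron--Severi group of $X$ is finitely generated, with no hypothesis on the characteristic, the singularities, or the reduction of $X$. It follows that algebraic and $\ell$-adic homological equivalence of line bundles agree up to torsion. The heart of the proof is the construction of one formal model which carries a fixed power of every line bundle, up to algebraic equivalence and a finitely generated error.
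\end{abstract}

\section{Introduction}
Severi and N\'eron proved the \textit{theorem of the base}: the line bundles on a projective variety form a finitely generated group modulo algebraic equivalence. The theorem holds for every proper scheme over an algebraically closed field \cite[XIII, Th\'eor\`eme 5.1]{SGA6}, and for compact complex spaces it is a consequence of the exponential sequence. A proper rigid analytic space need not be algebraic, and it has no exponential sequence. Hartl and L\"utkebohmert \cite{HL00} proved the theorem for smooth proper rigid spaces over a discretely valued field that have a strictly semistable formal model. The existence of such models is open, and to our knowledge so was the theorem of the base, even for smooth spaces over $\mathbb{C}_p$. In this paper we prove it for all proper rigid spaces.

Fix an algebraically closed field $C$, complete for a nontrivial non-archimedean absolute value, with valuation ring $\cO_C$ and residue field $k$. For a rigid space $X$ over $C$, let $\Pic^0X\subseteq\Pic X$ be the subgroup generated by the classes $L_t\otimes L_{t'}^{-1}$, where $T$ is a connected rigid space, $L$ is a line bundle on $X\times T$, and $t,t'\in T(C)$. The \textit{N\'eron--Severi group} is
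\[\NS(X)=\Pic X/\Pic^0X.\]

One would like to compare $\NS(X)$ with the N\'eron--Severi group of the special fiber of a formal model. Every line bundle extends to some model, but the model depends on the bundle, and the N\'eron--Severi group of the special fiber grows under blowing up. The main task is therefore to find a single model that is good enough for all line bundles. In Section \ref{modelSection} we prove a slightly stronger form of the following.

\begin{Proposition}\label{introProp}
Let $X$ be a quasi-compact separated rigid space which is either smooth, or reduced with $\cha C>0$. There are a formal model $\fX$, an integer $N\ge1$, and a subgroup $P\subseteq\Pic X$ such that $L^N$ extends to a line bundle on $\fX$ for all $L\in P$, and $\Pic X/(P+\Pic^0X)$ is finitely generated.
\end{Proposition}

We prove this by constructing metrics on a cover of $X$ with polystable reduction, and then descending them. Norms give descent along flat covers. In characteristic $p$, where resolution of singularities is not available, the $p$-power map gives descent along blow-ups. In Section \ref{mainSection} we combine the proposition with a study of bounded families of coherent sheaves to obtain the main result.

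\begin{Theorem}\label{main}
If $X$ is a proper rigid space over $C$, then $\NS(X)$ is finitely generated.
\end{Theorem}

Here $X$ may be singular, reducible or non-reduced, and $C$ and $k$ may have any characteristic. For a proper space over an arbitrary complete non-archimedean field, the theorem applies to the geometric N\'eron--Severi group. In Section \ref{consequences} we deduce rigid analogues of Matsusaka's theorem and of the inequality $\rho\le b_2$.

\begin{Corollary}\label{introCor}
Let $X$ be proper over $C$ and let $\ell\ne\cha k$ be a prime. The first Chern class induces an injection $\NS(X)\otimes\bZ_\ell\to H^2_{\et}(X,\bZ_\ell(1))$ with torsion-free cokernel. In particular, a line bundle has torsion $\ell$-adic Chern class if and only if a positive power of it lies in $\Pic^0X$.
\end{Corollary}

Besides \cite{HL00}, the rigid Picard functor has been studied by Warner \cite{War17} (representability in characteristic $0$), by Li \cite{Li20} (spaces with projective reduction), and by Heuer \cite{Heu24} (topologically torsion line bundles). We do not use these results, nor any representability of the rigid Picard functor.

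\subsection{Acknowledgments}
Several of the ideas below are borrowed. The use of line bundles with constant transition functions to remove the obstruction to extending over a model comes from \cite{HL00}. Berkovich \cite{Ber15} used Gabber's uniformization theorem to reach singular analytic spaces. Extending sections from a closed subspace after taking $p$-power roots of their ambiguity, that is, after raising them to a $p$-power, goes back to Keel \cite{Kee99}; compare the descent theorems of \cite{BS17}. Our treatment of bounded families follows that of Grothendieck and Kleiman for schemes \cite[XIII]{SGA6}.

\section{Line Bundles on a Fixed Formal Model}\label{modelSection}
Fix $\pi\in C$ with $0<|\pi|<1$. We call a rigid space $X$ \textit{compact} if it is quasi-compact and separated. Its Berkovich space $|X|$ is then compact Hausdorff, and surjectivity will always refer to Berkovich points. A \textit{model} of $X$ is an admissible formal $\cO_C$-scheme $\fX$ with generic fiber $\fX_\eta=X$. We use Raynaud's theory freely \cite{BL1}: after admissible blow-ups, morphisms and finite quasi-compact open covers extend to models.

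A model is \textit{normalized} if its special fiber $\fX_k$ is reduced. In that case $\cO(\fU)$ is the ring $\cO(\fU_\eta)^\circ$ of functions bounded by $1$, for every open $\fU\subseteq\fX$. As $C$ is algebraically closed, every model of a reduced space is dominated by a normalized one which is finite over it \cite{BLR}.

\begin{Definition}
A \textit{metric} on a line bundle $L$ is a choice of norm on the fiber $L\otimes\mathcal H(x)$ for each $x\in|X|$. A \textit{unit frame} is a section of norm $1$ at every point. A metrized line bundle \textit{comes from} a model $\fX$ if $\fX$ is covered by opens $\fU$ such that there is a unit frame on $\fU_\eta$.

A set $S$ of metrized line bundles on a compact space $X$ is \textit{uniform} if there are $\fX$ and $N\ge1$ such that $L^N$ comes from $\fX$ for every $L\in S$. A morphism $g:Y\to X$ of compact spaces \textit{detects uniformity} if $S$ is uniform whenever $g^*S$ is.
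\end{Definition}

\begin{Remark}\label{formalities}
If $L$ comes from a normalized model $\fX$, its sections of norm at most $1$ form a line bundle on $\fX$. Uniformity is preserved by pullback. Hence if $g\circ h$ detects uniformity, so does $g$. Morphisms that detect uniformity are closed under composition, and they include $\coprod U_i\to X$ for every finite cover by compact opens.
\end{Remark}

We begin with two less formal examples.

\begin{Lemma}\label{flat}
Let $g:Y\to X$ be a flat surjection of compact spaces with zero-dimensional fibers, where $X$ is reduced. Then $g$ detects uniformity.
\end{Lemma}
\begin{proof}
Passing to powers, assume that all members of $g^*S$ come from $\fY$. By formal flattening \cite[Theorems 4.1 and 5.2]{BL2}, we may refine $\fY$ so that $g$ has a flat model $\fY\to\fX$, and after a base change $\fX$ is normalized. Closed points of $\fX$ lift to $\cO_C$-points, so this model is surjective and quasi-finite. Let $n_0$ bound the lengths of its closed fibers.

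Fix $L\in S$, a closed point $x\in\fX$, and a point $y$ above it. By the \'etale local structure of quasi-finite morphisms, applied modulo $\pi$, there are an \'etale neighborhood $\fU$ of $x$ and an open $\fV\subseteq\fY\times_\fX\fU$ which is finite locally free over $\fU$, of some degree $n\le n_0$, with $y$ as its only point above $x$. After shrinking $\fU$, the bundle $g^*L$ has a unit frame on $\fV_\eta$. The norm of this frame is a unit frame of $L^n$ on $\fU_\eta$.

Thus the sections of $L^{n_0!}$ of norm at most $1$ form an invertible module on the \'etale site of $\fX$. Such a module is Zariski locally free, so $L^{n_0!}$ comes from $\fX$.
\end{proof}

\begin{Lemma}\label{blowup}
Suppose $\cha C=p>0$. Let $X=\Sp A$ be a reduced affinoid, let $g:X'\to X$ be the blow-up of an ideal $I\subseteq A$, and let $Z=V(I)$ with its reduced structure. Then $X'\sqcup Z\to X$ detects uniformity.
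\end{Lemma}
\begin{proof}
Passing to powers, assume that the pullbacks of the members of $S$ to $X'$ and to $Z$ come from fixed models. Choose generators $f_i$ of $I$, and call the domains $\{\max|f_i|\le\epsilon\}$, for $\epsilon\in|C^*|$, \textit{tubes}. The domain $\{\max|f_i|\ge\epsilon\}$ is a compact open of $X'$. It therefore suffices to find one tube on which $S$ is uniform.

\textit{Step 1: the models.} There is a model of $X$ in which the closure of $Z$ dominates the given model of $Z$. The claim is local on $X$, so we may assume that each $L|_Z$ comes from an affine model, and hence from $\Spf\cO(Z)^\circ$. For every $L\in S$ there are then sections of norm at most $1$
\begin{equation}\label{dualBasis}
e_1,\dots,e_r\in L(Z),\qquad e_1^*,\dots,e_r^*\in L^{-1}(Z),\qquad\text{with }\sum_je_je_j^*=1.
\end{equation}

The space $X'$ is reduced, so there is a model $\fX'$ on which each metrized bundle $g^*L$ is given by a line bundle $\cL$. Let $E=g^{-1}(Z)$ with its reduced structure, and let $\fE\subseteq\fX'$ be its flat closure. We may assume that $\fE$ is normalized. Indeed, the normalization $\fE^\nu$ is the blow-up of $\fE$ in the open ideal $\pi^c\cO_{\fE^\nu}$ for $c\gg0$, and we can blow up the preimage of this ideal in $\fX'$. Write $\cI_\fE$ for the ideal of $\fE$.

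\textit{Step 2: choices that do not depend on $L$.} Choose a tube $T$ so small that $|\cI_\fE|\le|\pi|$ on $T'=g^{-1}(T)$. This is possible by compactness. Let $\fT'$ be a normalized model of $T'$ mapping to $\fX'$, so that $\cI_\fE\cO_{\fT'}\subseteq\pi\cO_{\fT'}$. By Serre vanishing and GAGA there is an $n\ge1$ such that $J=I^n\cO_{T'}$ satisfies
\begin{equation}\label{serre}
H^0(T',J)=I^n\cO(T),\qquad H^i(T',J)=0\quad(i>0).
\end{equation}
Let $\cJ\subseteq\cO_{\fT'}$ be the coherent ideal of sections lying in $J$. Its \v Cech complex for a finite affine cover consists of the unit balls in a complex of Banach spaces, and that complex is exact in positive degrees. By the open mapping theorem, some power $\pi^a$ kills $H^1(\fT',\cJ)$ and $H^2(\fT',\cJ)$. Finally, choose a power $q>2a$ of $p$ such that $J$ contains the $q$-th power of the ideal of $E$. Then
\begin{equation}\label{frobenius}
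d^q=\pi^q(d/\pi)^q\in\pi^q\cJ\qquad\text{for every local section $d$ of }\cI_\fE\cO_{\fT'}.
\end{equation}

\textit{Step 3: for each $L\in S$, the module $H=H^1(\fT',\cJ\otimes\cL^q)$ is killed by $\pi^{2a}$.} Since $\fE$ is normalized, the sections in (\ref{dualBasis}) pull back to sections of $\cL^{\pm1}|_\fE$. Lift them locally to sections $\tilde e_j$ and $\tilde e_j^*$ of $\cL^{\pm1}$. We are in characteristic $p$, so by (\ref{frobenius}) the $q$-th powers of these lifts are well defined on $\fT'$ modulo $\pi^q\cJ$. They give maps
\[\cL^q/\pi^q\longrightarrow(\cO_{\fT'}/\pi^q)^r\longrightarrow\cL^q/\pi^q\]
whose composite is $(\sum\tilde e_j\tilde e_j^*)^q=1$. So $(\cJ\otimes\cL^q)/\pi^q$ is a direct summand of $(\cJ/\pi^q)^r$. As $\pi^{2a}$ kills $H^1(\fT',\cJ/\pi^q)$, it kills $H/\pi^qH$. In other words,
\[\pi^{2a}H\subseteq\pi^{q-2a}\cdot\pi^{2a}H.\]
By (\ref{serre}), the projection formula and the open mapping theorem, $H$ is killed by some power of $\pi$. Iterating the inclusion gives $\pi^{2a}H=0$.

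\textit{Step 4: extending the sections.} The differences of the local sections $\tilde e_j^{\,q}$ are $\pi^q$ times a cocycle with values in $\cJ\otimes\cL^q$. By Step 3 they form a coboundary. Hence there is an $s_j\in H^0(\fT',\cL^q)$ which is locally congruent to $\tilde e_j^{\,q}$ modulo $\cJ$. Let $\hat e_j\in L(T)$ be any lift of $e_j$. By the choice of $q$,
\[s_j-g^*\hat e_j^{\,q}\in H^0(T',J\otimes g^*L^q)=I^nL^q(T).\]
So $s_j$ is the pullback of a section of $L^q$ on $T$ that restricts to $e_j^q$ on $Z$. We call this section $s_j$ as well. It has norm at most $1$, because $T'$ and $Z$ cover $T$. The same argument for $L^{-1}$ gives sections $s_j^*$ of $L^{-q}$.

The function $\sum s_js_j^*-1$ lies in the kernel of $\cO(T)^\circ\to\cO(Z)$. This ideal is $\pi$-saturated, hence finitely generated \cite[Section 1]{BL1}. Choose a tube $T_0\subseteq T$ on which its generators have absolute value less than $1$. This tube does not depend on $L$. The opens of $\Spf\cO(T_0)^\circ$ on which the functions $s_js_j^*$ are invertible form a cover, and $s_j$ is a unit frame on the $j$-th one. Thus $S$ is uniform on $T_0$.
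\end{proof}

We now introduce the covers on which metrics will be constructed.

\begin{Definition}\label{smallDef}
An affine formal scheme $\fY$ is \textit{small polystable} if it is \'etale over
\[\Spf\cO_C\langle t_{l,i},s_j\rangle\Big/\Big(\prod_{i=0}^{m_l}t_{l,i}-\varpi_l:1\le l\le n\Big),\qquad0<|\varpi_l|<1,\]
and if, for all nonempty subsets $I_l\subseteq\{0,\dots,m_l\}$, the smooth stratum
\[\{t_{l,i}=0\text{ for all $l$ and all }i\in I_l\}\subseteq\fY_k\]
is nonempty and connected. A \textit{polystable cover} of a compact space $X$ is a surjection $\fY_\eta\to X$, where $\fY$ is a finite disjoint union of small polystable formal schemes.
\end{Definition}

Every point of a strictly semistable or strictly polystable formal scheme has a small polystable neighborhood. To find one, absorb the $t_{l,i}$ that are invertible at the point into one that is not, treat them as extra variables $s_j$, and shrink.

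\begin{Proposition}\label{covers}
Every compact space $X$ has a polystable cover. If $X$ is smooth, or if $X$ is reduced and $\cha C>0$, then $X$ has a polystable cover that detects uniformity.
\end{Proposition}
\begin{proof}
Temkin \cite{Tem17} shows that a smooth compact space has an \'etale cover (quasi-\'etale in Berkovich's terminology) by a quasi-compact space with a strictly semistable model. Together with Lemma \ref{flat}, this settles the smooth case. In characteristic $0$, the first assertion follows by resolving the singularities of $X_{\mathrm{red}}$ \cite[Theorem 5.2.2]{Tem12}.

It remains to treat reduced $X$ in characteristic $p$. We use induction on $\dim X$, and may assume $X=\Sp A$. The ring $A$ is excellent. By Gabber's weak local uniformization theorem \cite[VII, Th\'eor\`eme 1.1, and II, Th\'eor\`eme 3.2.1]{ILO}, there is a proper, surjective, generically finite $V\to\Spec A$ which, Zariski locally on $V$, factors through regular affine $A$-schemes of finite type. By flattening \cite[I, 5.2.2]{RG71}, we may assume that $V$ is finite, flat and surjective over the blow-up of an ideal whose zero locus $Z$ is nowhere dense.

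The analytification of a regular $A$-scheme of finite type is smooth, as $C$ is algebraically closed. So the compact space $V^{\mathrm{an}}$ has a finite affinoid cover $(V_j)$ such that each $V_j\to X$ factors through a smooth affinoid $W_j$. By Lemmas \ref{flat} and \ref{blowup}, the surjection $Z\sqcup\coprod V_j\to X$ detects uniformity. By Remark \ref{formalities}, so does $Z\sqcup\coprod W_j\to X$. Now apply the inductive hypothesis to $Z$, and the smooth case to the $W_j$.
\end{proof}

For a model $\fY$, let $\cA$ be the sheaf on $\fY_k$ whose sections over $\fU$ are the functions $|\fU_\eta|\to\mathbb R_{>0}$ that are, locally on $\fU$, the absolute value of an invertible analytic function. Put $A(\fY)=H^0(\fY_k,\cA)$. The ratio of two metrics on a line bundle which both come from $\fY$ lies in $A(\fY)$.

\begin{Lemma}\label{polystable}
Let $\fY$ be small polystable.
\begin{enumerate}[label=(\arabic*)]
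\item The group $A(\fY)$ is generated by the constants $|C^*|$ and the functions $|t_{l,i}|$.
\item Every line bundle on $\fY_\eta$ has a metric that comes from $\fY$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We first prove two local statements. Near any point of $\fY$, a given line bundle $L$ on $\fY_\eta$ is trivial, and a given invertible function $u$ satisfies $|u|=\gamma\prod|t_{l,i}|^{a_{l,i}}$ with $\gamma\in|C^*|$ and $a_{l,i}\in\bZ$.

Write $\fY=\Spf\widehat B$, where $B$ is \'etale over $\cO_C[t,s]/(\prod_it_{l,i}-\varpi_l)$. Finite projective modules over $\widehat B[1/\pi]$ descend to $B^h[1/\pi]$, where $B^h$ is the henselization along $\pi$ \cite[Corollary 5.4.42]{GR03}. After replacing $B$ by an \'etale neighborhood of $V(\pi)$, we may therefore assume that $L$ is defined over $B[1/\pi]$. Approximating $u$ and $u^{-1}$, and inverting an element of $1+\pi B$, we may also assume that $u\in B[1/\pi]^*$. This does not change $|u|$.

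These data descend to a finitely generated subring $R_0\subseteq\cO_C$ containing $\pi$ and the $\varpi_l$. By de Jong \cite[Theorems 4.1 and 8.2]{dJ96}, there is a regular alteration of $\Spec R_0$ on which the zero locus of $\pi\prod\varpi_l$ has strict normal crossings. The map $\Spec\cO_C\to\Spec R_0$ lifts to the alteration, because $\cO_C$ is a valuation ring with algebraically closed fraction field. Thus the data are defined over a regular local ring $R\to\cO_C$, in which the prime factors $z_1,\dots,z_b$ of $\pi\prod\varpi_l$ are part of a regular system of parameters.

Let $B_R$ be the resulting model of $B$, and give it the log structure generated by the $z_j$ and the $t_{l,i}$. It is log smooth over the log regular ring $R$, so it is log regular \cite[Theorem 8.2]{Kat94}. Its log structure is trivial exactly where $z=\prod z_j$ is invertible. For each local ring $D$ of $B_R$ we have two standard facts.
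\begin{itemize}
\item The group $D[1/z]^*$ is generated by $D^*$, the $z_j$ and the $t_{l,i}$ \cite[Theorem 11.6]{Kat94}.
\item The class group of the normal ring $D$ is generated by the components of $V(z)$ (\cite[Corollary 12.6.43]{GR}, \cite{Ish}). Hence $\Pic D[1/z]=0$.
\end{itemize}
Pulling back to $\fY$ gives both local statements.

The components of $\fY_k$ are indexed by tuples $(i_l)_l$. At the Shilov point of such a component we have $|t_{l,i_l}|=|\varpi_l|$, while the other $t_{l,i}$ have absolute value $1$. By the maximum principle, a section of $\cA$ is determined by its values at these points. All the components pass through a common point, so the local statement at that point gives (1).

Put $D_{l,i}=\{t_{l,i}=0\}\subseteq\fY_k$. Evaluating at the Shilov points also shows that the only local relations among our generators are $\prod_i|t_{l,i}|=|\varpi_l|$. So there is an exact sequence of Zariski sheaves
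\[0\longrightarrow\bZ^n\longrightarrow|C^*|\oplus\bigoplus_{l,i}\bZ_{D_{l,i}}\longrightarrow\cA\longrightarrow0.\]
Every intersection of components of $\fY_k$ is irreducible. By Mayer--Vietoris, a constant sheaf on a union of components therefore has the cohomology of a simplex. Hence $H^1(\fY_k,\cA)=0$. Since $L$ is locally trivial on $\fY$, the metrics on $L$ that come from opens of $\fY$ form an $\cA$-torsor, and (2) follows.
\end{proof}

We can now prove the main result of this section. Proposition \ref{introProp} is the case $X'=X$.

\begin{Proposition}\label{oneModel}
Let $f:X'\to X$ be a surjection of compact spaces, where $X'$ is either smooth, or reduced with $\cha C>0$. There are a normalized model $\fX'$ of $X'$, an integer $N\ge1$, and a subgroup $P\subseteq\Pic X$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For all $L\in P$, the bundle $f^*L^N$ extends to a line bundle on $\fX'$.
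\item The group $\Pic X/(P+\Pic^0X)$ is finitely generated.
\end{enumerate}
\end{Proposition}
\begin{proof}
Choose a polystable cover $Y=\fY_\eta\to X'$ that detects uniformity, and let $g:Y\to X$ be the composite. Let $P$ be the group of line bundles that admit a metric whose pullback to $Y$ comes from $\fY$. Then (1) holds by the choice of the cover.

For (2), choose a polystable cover $Y_1=(\fY_1)_\eta\to Y\times_XY$. The two projections $p_1,p_2:Y_1\to Y$ extend to maps $\fY_1\to\fY$, since $\fY$ is affine and $\fY_1$ is normalized. Given $L\in\Pic X$, use Lemma \ref{polystable}(2) to choose a metric $\|\cdot\|$ on $g^*L$ that comes from $\fY$, and put
\[c=p_1^*\|\cdot\|\,/\,p_2^*\|\cdot\|\in A(\fY_1).\]
Let $Q$ be the quotient of $A(\fY_1)$ by the locally constant $|C^*|$-valued functions and by the ratios $p_1^*\phi/p_2^*\phi$ with $\phi\in A(\fY)$. Then $L\mapsto c$ defines a homomorphism $\Pic X\to Q$, and $Q$ is finitely generated by Lemma \ref{polystable}(1). It suffices to show that the kernel lies in $P+\Pic^0X$.

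Let $L$ be in the kernel. We can choose the metric so that $c$ is locally constant, with values in a finitely generated, hence free, subgroup $\Lambda\subseteq|C^*|$. The function $c$ factors through the continuous surjection $|Y_1|\to|Y|\times_{|X|}|Y|$. Indeed, if $y$ and $y'$ lie over $x$, then $c(y,y')=\|v\|_y/\|v\|_{y'}$ for any nonzero $v\in L\otimes\mathcal H(x)$. All these spaces are compact Hausdorff, so $c$ is a locally constant cocycle on $|Y|\times_{|X|}|Y|$.

This cocycle is trivial locally on $|X|$. To see this, fix $y_0$ over $x$, and extend $c(\cdot,y_0)$ from the fiber over $x$ to a locally constant function $b$ on a neighborhood of that fiber. By compactness, $c(y,y')=b(y)/b(y')$ above some neighborhood of $x$. We obtain an open cover $(U_i)$ of $|X|$ and locally constant functions $b_i:g^{-1}(U_i)\to\Lambda$ that trivialize $c$. The ratios $b_i/b_j$ descend to locally constant functions on $U_i\cap U_j$.

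For $\chi\in\Hom(\Lambda,C^*)$, let $M_\chi$ be the line bundle with frames $m_i$ on $U_i$ satisfying $m_i=\chi(b_i/b_j)m_j$. These bundles form a family over the torus $\Hom(\Lambda,\bG_m)$, so they lie in $\Pic^0X$. Choose $\chi$ with $|\chi(\lambda)|=\lambda$ for all $\lambda\in\Lambda$. The sections $\chi(b_i)^{-1}m_i$ glue to a frame of $g^*M_\chi$, which we declare to be a unit frame. This metric comes from $\fY$. It satisfies $\|m_i\|=b_i$, so its cocycle is $c$.

The induced metric on $g^*(L\otimes M_\chi^{-1})$ thus has trivial cocycle. Since $g$ is surjective, it is the pullback of a metric on $L\otimes M_\chi^{-1}$. Therefore $L\otimes M_\chi^{-1}\in P$.
\end{proof}

\section{Finite Generation}\label{mainSection}
In this section $X$ is a proper rigid space over $C$.

\begin{Definition}
A set of coherent sheaves on $X$ is \textit{bounded} if there are an affinoid $T$ and a coherent sheaf $\cF$ on $X\times T$ such that every member of the set is isomorphic to a fiber $\cF_t$ with $t\in T(C)$.
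\end{Definition}

We do not require $\cF$ to be flat. Finite unions, tensor products and pullbacks of bounded sets are clearly bounded.

\begin{Remark}\label{general}
We will use two facts about a proper morphism $W\to T$ and a coherent sheaf on $W$. First, its higher direct images are coherent \cite{Kie67}. Second, if $T$ is reduced, the sheaf is flat over the complement of a nowhere dense analytic subset of $T$ \cite[Theorems 10.3.2 and 10.3.7]{Duc18}.

To prove a finiteness statement about all the fibers of a family over an affinoid, it suffices by Noetherian induction to treat the \textit{general} fibers over an integral affinoid. These are the fibers outside a proper Zariski closed subset.
\end{Remark}

\begin{Lemma}\label{operations}
Let $S$ and $S'$ be bounded sets of coherent sheaves on $X$. The following sets are bounded.
\begin{enumerate}[label=(\arabic*)]
\item The kernels and cokernels of all maps from members of $S$ to members of $S'$.
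\item All extensions of members of $S$ by members of $S'$.
\item The direct images of the members of $S$ under a fixed morphism $h$ of proper spaces.
\end{enumerate}
\end{Lemma}
\begin{proof}
Taking a product, we may assume that all pairs of members occur as $(\cF_t,\cG_t)$ over one affinoid $T=\Sp A$. We may assume that $T$ is integral and $t$ is general. In particular $t$ is a regular point, so its residue field $\kappa$ is a perfect $A$-module, and $\cF$ and $\cG$ are flat at $t$. It follows that
\[R\Hom(\cF,\cG)\otimes^{\mathbf L}_A\kappa=R\Hom(\cF_t,\cG_t),\qquad R(h\times1)_*\cF\otimes^{\mathbf L}_A\kappa=Rh_*\cF_t.\]
The $A$-modules $\Ext^i(\cF,\cG)$ are finite, and the sheaves $R^i(h\times1)_*\cF$ are coherent. For general $t$, those with $i\le\dim T+1$ are flat at $t$. Hence $\Hom$, $\Ext^1$ and $h_*$ commute with passage to a general fiber. This proves (3).

Choose generators $\xi_1,\dots,\xi_m$ of $\Hom(\cF,\cG)$, or of $\Ext^1(\cF,\cG)$, and consider $\sum u_i\xi_i$ over $\Sp A\langle u_1,\dots,u_m\rangle$. For general $t$, every map or extension class at $t$ is a nonzero scalar multiple of a fiber of this element. Scaling does not change the kernel, the cokernel or the middle term. This proves (2), and reduces (1) to the fibers of a single map $\phi:\cF\to\cG$ over an affinoid. Cokernels commute with passage to fibers. Kernels do so wherever $\cG$ and $\operatorname{coker}\phi$ are flat, so a second Noetherian induction finishes the proof.
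\end{proof}

\begin{Lemma}\label{finiteImage}
A bounded set of line bundles has finite image in $\NS(X)$.
\end{Lemma}
\begin{proof}
Let $\cF$ be coherent on $X\times T$, with $T$ an integral affinoid. By properness, the largest open $T^\circ\subseteq T$ over which $\cF$ is invertible is Zariski open. If $\cF$ is flat at $t$ and $\cF_t$ is invertible, then $t\in T^\circ$. A nonempty Zariski open in an irreducible rigid space is connected \cite[Section 2.2]{Con99}. So all general invertible fibers have the same class in $\NS(X)$.
\end{proof}

The next lemma takes care of singularities, nilpotents and $p$-th roots at once.

\begin{Lemma}\label{descent}
Let $S$ be a set of line bundles on $X$. Then $S$ is bounded in each of the following cases.
\begin{enumerate}[label=(\arabic*)]
\item The set $f^*S$ is bounded for some proper surjection $f:X'\to X$.
\item We have $\cha C=p>0$, and $\{L^q:L\in S\}$ is bounded for some power $q$ of $p$.
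\end{enumerate}
\end{Lemma}
\begin{proof}
For (1), call a coherent sheaf $\cG$ on $X$ \textit{good} if $\{L\otimes\cG:L\in S\}$ is bounded. By Lemma \ref{operations}, good sheaves are closed under kernels, cokernels and extensions. By the same lemma and the projection formula, the direct image of any coherent sheaf along a proper morphism that factors through $f$ is good.

We show that every $\cG$ is good, by induction on the dimension of its support $Z$. Give $Z$ its reduced structure. After filtering $\cG$, we may assume that it is an $\cO_Z$-module. Put $Z'=X'\times_XZ$, and let $h_1:Z'\to Z$ and $h_2:Z'\times_ZZ'\to Z$ be the projections. The sheaf
\[\cG'=\ker\big(h_{1*}h_1^*\cG\rightrightarrows h_{2*}h_2^*\cG\big)\]
is good. Over a dense Zariski open of $Z$ the map $h_1$ is faithfully flat, and there $\cG\to\cG'$ is an isomorphism by descent \cite{BG98}. So the kernel and cokernel of $\cG\to\cG'$ are good by induction, and hence $\cG$ is good. Taking $\cG=\cO_X$ proves (1).

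For (2), the relative Frobenius $F:X\to X^{(q)}$ is finite and surjective, and $F^*L^{(q)}\cong L^q$. By (1), the bundles $L^{(q)}$ form a bounded set on $X^{(q)}$. The $q$-power map is a topological automorphism of $C$, so twisting back shows that $S$ is bounded.
\end{proof}

Our supply of bounded sets comes from formal geometry. Recall that every model of a proper rigid space is proper \cite{Tem00}.

\begin{Lemma}\label{formal}
Let $\fX$ be a normalized model of $X$. Consider the line bundles on $\fX$ whose class in $\NS(\fX_k)$ is zero. Their generic fibers form a bounded set.
\end{Lemma}
\begin{proof}
We may assume that $\fX$ is connected. Choose an $\cO_C$-point of it, and put $\fX_n=\fX\otimes\cO_C/\pi^n$. This scheme is proper, flat and finitely presented, with reduced connected geometric fiber. So its Picard functor is an algebraic space $P_n$, locally of finite presentation over $\cO_C/\pi^n$ (\cite[Theorem 7.3]{Art69}, \cite[Tag 0D2C]{Stacks}). The universal bundles, rigidified along the chosen point, are compatible as $n$ varies.

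The identity component of $\Pic_{\fX_k/k}$ is quasi-compact, so it lies in the image of an \'etale map $U_1\to P_1$ with $U_1$ affine. This lifts uniquely to compatible \'etale maps $U_n\to P_n$. The $U_n$ define an affine formal scheme $\fU$, topologically of finite type over $\cO_C$, together with a line bundle on $\fX\times\fU$.

A line bundle as in the statement gives compatible points of $P_n(\cO_C/\pi^n)$, whose common reduction lifts to $U_1(k)$. By \'etaleness they lift to an $\cO_C$-point of $\fU$. So its generic fiber occurs in the family over the affinoid $\fU_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\cha C>0$, let $X'=X_{\mathrm{red}}$. If $\cha C=0$, let $X'$ be a resolution of $X_{\mathrm{red}}$ \cite[Theorem 5.2.2]{Tem12}. In both cases $f:X'\to X$ is a proper surjection to which Proposition \ref{oneModel} applies. Let $\fX'$, $N$ and $P$ be as in that proposition.

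Let $\widetilde P$ be the group of pairs $(L,\cL)\in P\times\Pic\fX'$ with $\cL_\eta\cong f^*L^N$. It surjects onto $P$. Let $P_0\subseteq P$ be the image of the kernel of $\widetilde P\to\NS(\fX'_k)$, and let $G_0$ be the image of $P_0$ in $G=\NS(X)$. The theorem of the base for the proper scheme $\fX'_k$ shows that $P/P_0$ is finitely generated. By Proposition \ref{oneModel}(2), $G/G_0$ is therefore finitely generated.

Write $N=qn$, where $n$ is invertible in $C$, and $q$ is a power of the characteristic (or $q=1$ in characteristic $0$). By Lemma \ref{formal}, the set $\{f^*L^N:L\in P_0\}$ is bounded. By the two parts of Lemma \ref{descent}, so is $\{L^n:L\in P_0\}$. Hence $nG_0$ is finite by Lemma \ref{finiteImage}. It follows that $nG$ is finitely generated.

It remains to see that $G/nG$ is finite. This group is a quotient of $\Pic X/n\Pic X$, which embeds in $H^2_\et(X,\mu_n)$ by the Kummer sequence. For every prime $\ell\ne\cha C$, the groups $H^i_\et(X,\bZ/\ell)$ of a proper rigid space are finite. This is \cite[Theorem 1.1.1]{Ber15} if $\ell\ne\cha k$, and \cite[Theorem 3.17]{Sch13} if $\ell=\cha k$. By d\'evissage $H^2_\et(X,\mu_n)$ is finite, which completes the proof.
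\end{proof}

\section{Consequences and Examples}\label{consequences}
\subsection{Homological Equivalence}
Let $X$ be proper over $C$, and fix a prime $\ell\ne\cha k$.

\begin{proof}[Proof of Corollary \ref{introCor}]
Let $L$ be a line bundle on $X\times T$ with $T$ connected. By base change \cite[Theorem 7.7.1]{Ber93}, the second direct image of $\mu_{\ell^n}$ along $X\times T\to T$ is the constant sheaf with value $H^2_\et(X,\mu_{\ell^n})$. So the Chern class of $L_t$ does not depend on $t$. Hence $\Pic^0X\subseteq\ell^n\Pic X$, and the Kummer sequence gives exact sequences of finite groups
\[0\longrightarrow\NS(X)/\ell^n\longrightarrow H^2_\et(X,\mu_{\ell^n})\longrightarrow H^2_\et(X,\bG_m)[\ell^n]\longrightarrow0.\]
Their inverse limit is exact. Its first term is $\NS(X)\otimes\bZ_\ell$ by Theorem \ref{main}. Its last term is a Tate module, which is torsion-free.
\end{proof}

In particular the rank of $\NS(X)$ is at most the second $\ell$-adic Betti number. We also obtain two statements that do not mention the N\'eron--Severi group.

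\begin{Corollary}
Let $X$ be a proper rigid space over $C$.
\begin{enumerate}[label=(\arabic*)]
\item The group $H^2_\et(X,\bZ_\ell)$ is torsion-free for all but finitely many $\ell$.
\item The group $\Pic^0X$ is $\ell$-divisible for every $\ell\ne\cha k$.
\end{enumerate}
\end{Corollary}
\begin{proof}
By Corollary \ref{introCor}, the torsion of $H^2_\et(X,\bZ_\ell(1))$ is the $\ell$-primary part of the finite group $\NS(X)_{\mathrm{tors}}$. This gives (1). For (2), let $\ell^n$ kill this $\ell$-primary part. By the previous proof, any $L\in\Pic^0X$ can be written as $M^{\ell^{n+1}}$. The class of $M$ in $\NS(X)$ has $\ell$-power order, so $M^{\ell^n}$ is an $\ell$-th root of $L$ in $\Pic^0X$.
\end{proof}

\subsection{Bounded and Unbounded Families}
On a projective variety, the algebraically trivial line bundles form a bounded set. This fails for proper rigid spaces, which is why the bundles $M_\chi$ had to be split off in Proposition \ref{oneModel}.

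\begin{Example}
Let $X=(\mathbb A^2\setminus\{0\})/\pi^\bZ$ be a Hopf surface. For $a\in C^*$, let $M_a$ be the line bundle whose sections are the functions with $h(\pi z)=ah(z)$. These bundles form a family over $\bG_m$, so they lie in $\Pic^0X$. Homogeneous polynomials show that $h^0(X,M_{\pi^n})\ge n+1$. On the other hand, $h^0$ is bounded on every bounded set, by Lemma \ref{operations}(3) applied to $X\to\Sp C$. So $\Pic^0X$ is not bounded.
\end{Example}

For singular spaces it matters that our bounding families consist of arbitrary coherent sheaves.

\begin{Example}
Let $X$ be a cuspidal cubic. Its line bundles of degree $0$ are parametrized by $\bG_a$, so they do not all occur in one family of line bundles over an affinoid. They do become trivial on the normalization, so they form a bounded set by Lemma \ref{descent}. The family that exhibits this must therefore have fibers that are not invertible, or fail to be flat.
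\end{Example}

\end{document}
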